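# Fitting mixtures of unknown distributions with a prescribed number of components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give global approximation guarantees for fitting latent class and latent profile models, meaning mixtures of $k$ product distributions in $M$ variables with $T$ values or bins each. We assume no separation or identifiability, and the model need not be correct. For any distribution whose conditional probabilities can be evaluated, we find a $k$-component mixture whose total variation error is within $\epsilon$ of the optimum, in time $\mathrm{poly}(MT)\exp[k\,\mathrm{poly}(\log k,1/\epsilon)]$. Under the exponential time hypothesis the dependence on $k$ is optimal up to logarithmic factors in the exponent. If $O(k/\epsilon^2)$ components are allowed, the dependence on $k$ becomes quasi-polynomial. Both algorithms extend to the case where only independent observations are available, at the cost of a factor $(MT)^{O(\log(k/\epsilon))}$, with a constant-factor guarantee in Hellinger distance. The previous bound for learning a mixture with $k$ output components was $M^{O(k^3)}$.

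## I. Introduction

Latent class and latent profile analysis aim to split a population into a few groups, within each of which the measured variables are independent. Newman [1] has proposed a flexible version in which each variable's distribution in each group is a convex combination of basis functions, and has fitted it by expectation-maximization (EM) and Gibbs sampling. As he notes, EM may stop at a local optimum. This raises a basic question: when nothing is known about the distributions, how hard is it to find a fit close to the global optimum?

The question asks for more than a density estimate. A general estimate of the joint density contains no groups, and a mixture with an enormous number of components explains little. If $k$ groups describe the data, we want a description with about $k$ groups. Nor can we proceed by recovering the true components, because these need not be determined. The uniform distribution on $\{0,1\}^M$, for example, can be split into $k$ product distributions along any decision tree with $k$ leaves.

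Our approach rests on the following observation. If the current fit is worse than the best one, the gradient of the objective is a bounded function that tells the two apart. This function, together with a single random point from each optimal component, is enough to move the current components closer to the optimal ones. From a suitable start, the number of moves needed is polylogarithmic in $k$ and independent of $M$ and $T$. We can therefore afford to guess the points.

### A. Previous work

Feldman, O'Donnell, and Servedio [2] learn a mixture of $k$ binary product distributions in time $(M/\epsilon)^{O(k^3)}$, returning $k$ components. Chen and Moitra [3] reduce the exponent to $O(k^2)$ but return more components. They also record the question of whether the exponent $O(\log k)$ is attainable, and show that statistical query algorithms cannot attain it when $\epsilon\le k^{-c\sqrt k}$. Both algorithms assume the model is correct. Gordon et al. [4] recover the parameters in time exponential in $k$ under a separation assumption.

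Bhaskara, Suresh, and Zadimoghaddam [5] fit axis-aligned Gaussian mixtures with $O(k/\epsilon^3)$ components, in time exponential in $M$. For $M=2$ our problem is nonnegative matrix factorization, for which Arora et al. [6] give an approximation algorithm in Frobenius norm with running time exponential in a polynomial of $k$.

Several of our ingredients are borrowed.

- Adding components one at a time goes back to Frank and Wolfe [7] and Li and Barron [8]. The use of nonnegativity to keep their number linear in $k$ is due to [5].
- Multiplicative updates driven by a distinguishing function, with relative entropy as the potential, appear for instance in [9].
- Our treatment of sampled data follows Bakshi et al. [10] in maintaining candidates one coordinate at a time and truncating expansions around them. It also uses sum-of-squares densities [11,12], vertex-direction likelihood ascent [13], and the robustness of maximum likelihood on convex models [14], which we derive using the statistic of [15].

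### B. Our contributions

The main new tool is a Monte Carlo search that approximately maximizes a nonlinear objective over product distributions, at a cost that is a fixed polynomial in $M$ and $T$. It yields two algorithms at constant accuracy. One returns $k$ components and costs $\exp[O(k\log^6k)]$. The other returns $O(k)$ components and costs $\exp[O(\log^6k)]$. We also prove that the gap between the two is real: under the exponential time hypothesis, nearly exponential time is needed even when a small constant fraction of extra components is allowed.

## II. The model

An observation is a point $x=(x_1,\dots,x_M)$ of $\Omega=\{1,\dots,T\}^M$, with $M,T\ge2$. The values may be categories or histogram bins, the latter being the piecewise constant basis of [1]. Smooth densities are treated in Section IV C.

A product distribution has the form $\mu(x)=\prod_j\mu_j(x_j)$. We write $\mathcal M_k$ for the set of mixtures $Q=\sum_{r=1}^k\pi_r\mu^r$ of product distributions, allowing zero weights. These are the normalized tensors of nonnegative rank at most $k$.

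We measure error by total variation distance and squared Hellinger distance,
$$
\mathrm{TV}(P,Q)=\tfrac12\sum_x|P(x)-Q(x)|,\qquad H(P,Q)=1-\sum_x\sqrt{P(x)Q(x)}.
$$
Recall that $\sqrt H$ is a metric, that $H$ is jointly convex and cannot increase under marginalization or binning, and that $H\le\mathrm{TV}\le\sqrt{2H}$. Relative entropy is denoted by $\mathrm{KL}$. For product distributions we also use
$$
\rho(\mu,\nu)=\sum_jH(\mu_j,\nu_j),
$$
whose square root is again a metric.

A fit $Q$ divides the data by assigning $x$ to component $r$ with probability $\pi_r\mu^r(x)/Q(x)$. Attaching this label preserves both distances. A good fit therefore gives labels conditional on which the variables are close to independent.

We call a distribution $R$ *known* if each conditional distribution $R(x_j=\cdot\mid x_1,\dots,x_{j-1})$ can be obtained at unit cost. Explicit tables, hidden Markov models, large mixtures, and autoregressive models all supply these conditionals efficiently. A known distribution can be evaluated and sampled in time $\mathrm{poly}(MT)$. We may assume $R>0$, since mixing in the uniform distribution with weight $\epsilon^2$ preserves access to the conditionals and changes all errors by $O(\epsilon)$.

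Each point $x$ then defines a *predictive product* $R^x$, the product distribution with marginals
$$
R^x_j(a)=R(x_j=a\mid x_1,\dots,x_{j-1}).
$$

Throughout, $0<\epsilon\le\frac12$ and $L=\log(2k/\epsilon)$, and all implied constants are absolute. Running times count real arithmetic operations, including square roots and logarithms, and draws from explicit finite distributions.

## III. Fitting the model

We first fit a known distribution $R$. Section III E reduces the case of sampled data to this one.

### A. Objective function

For $0<\lambda\le1$ define $\varphi$ by $\varphi(0)=0$ and
$$
\varphi'(u)=\min\Bigl\{1,\ \max\Bigl\{0,\ \frac{1+\lambda-u}{2\lambda}\Bigr\}\Bigr\}.
$$
This function is concave and nondecreasing, takes values in $[0,1]$, and is constant for $u\ge2$. For a nonnegative function $f$ on $\Omega$ let
$$
F(f)=\sum_xR(x)\,\varphi\bigl(f(x)/R(x)\bigr).
$$
We show in Appendix A that every distribution $Q$ satisfies
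$$
0\le1-F(Q)-\mathrm{TV}(R,Q)\le\epsilon/4\qquad\text{if }\lambda=\epsilon,\tag{1}
$$
$$
\tfrac12H(R,Q)\le\tfrac34-F(Q)\le3H(R,Q)\qquad\text{if }\lambda=1.\tag{2}
$$
In either case our task is to maximize $F$.

It is convenient to solve a slightly more general problem. Given a distribution $Q_0$ that we can evaluate, a weight $0<\gamma\le1$, and an integer $p\ge1$, we maximize
$$
J(Q)=\gamma^{-1}F\bigl((1-\gamma)Q_0+\gamma Q\bigr)\qquad\text{over }Q\in\mathcal M_p.
$$
The algorithm uses the parameters
$$
q=\lceil p/\epsilon\rceil,\qquad K=\frac{2q}{\gamma},\qquad t=\log\frac{2\sqrt K}{\epsilon},\qquad\Lambda=\frac{288\,tK}{\epsilon},
$$
$$
D=1+32t\Bigl(2+\log\frac{4\Lambda}{\epsilon}\Bigr),\qquad\eta=\frac{\epsilon}{16D+2},\qquad n=\Bigl\lceil\frac{4D}{\eta\epsilon}\Bigr\rceil.
$$
With $\ell=\log\bigl(2p/(\gamma\epsilon)\bigr)$ we have $D=O(\ell^2)$ and $n=O(\ell^4/\epsilon^2)$. None of these parameters depends on $M$ or $T$.

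### B. Starting points

We generate a starting product $\nu$ as follows.

1. Draw $y$ from $R$.
2. Define a distribution $W$ through its conditionals. Set $W^x_j=R^x_j$ if $\sum_{i\le j}H(R^x_i,R^y_i)\le4t$, and $W^x_j=R^y_j$ otherwise. This test involves only $x_1,\dots,x_{j-1}$, so $W$ can be sampled sequentially.
3. Draw $(MT)^3$ points from $W$, compute their empirical marginals $\hat\omega_j$, and set
$$
\nu_j(a)=\frac{\hat\omega_j(a)+1/(MT)}{1+1/M}.
$$

### C. Monte Carlo search

The basic move takes a positive product $\nu$, a function $G:\Omega\to[0,1]$, and a point $x$. For every variable $j$ and value $a$, estimate $\mathbb E_\nu[G\mid x_1,\dots,x_{j-1},a]$ by averaging $G$ over $\lceil(8M/\epsilon)^2\rceil$ independent completions drawn from $\nu$. Call the estimate $\hat m_j(a)$. The *proposal* is the product $\nu'$ with
$$
\nu'_j(a)=\nu_j(a)\bigl[1+\eta\hat g_j(a)\bigr],\qquad\hat g_j(a)=\hat m_j(a)-\sum_{a'}\nu_j(a')\hat m_j(a').\tag{3}
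$$
It is again positive and normalized.

One trial of the search consists of the following steps.

1. Choose weights $w_1,\dots,w_p$ uniformly among the probability vectors whose entries are multiples of $1/q$.
2. Generate independent starting products $\nu^1,\dots,\nu^p$.
3. Perform $n$ rounds of the following.
   - (a) Record $Q=\sum_rw_r\nu^r$, and fix $G=\varphi'\bigl([(1-\gamma)Q_0+\gamma Q]/R\bigr)$ for this round.
   - (b) For each $r$, draw $x$ from $\nu^r$ and compute the proposal (3).
   - (c) Accept each proposal independently with probability $\frac12$.

We run many trials, estimate $J$ for every recorded mixture by sampling from $R$, and return the mixture with the largest estimate. Appendix A proves the following.

**Proposition 1.** *For $0<\beta\le\frac12$, using $\mathrm{poly}(MT,\log(1/\beta))\exp[O(p\ell^6/\epsilon^2)]$ operations and evaluations of $Q_0$, the search returns with probability at least $1-\beta$ a mixture $Q\in\mathcal M_p$ with $J(Q)\ge\max_{\mathcal M_p}J-4\epsilon$.*

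Taking $p=k$ and $\gamma=1$ gives our first fitting algorithm.

### D. Adding components one at a time

The second algorithm uses only $p=1$. Let $k'=\lceil6k/(\lambda\epsilon)\rceil$ and let $Q_1$ be uniform. For $i=1,\dots,k'-1$, run the search with $Q_0=Q_i$, $\gamma=2/(i+3)$, and $\beta=1/(100k')$. If it returns the product $\mu$, set $Q_{i+1}=(1-\gamma)Q_i+\gamma\mu$. The output is $Q_{k'}$, which has $k'$ components.

### E. Fitting from observations

Suppose now that we have only independent observations from a distribution $P$. We construct a known distribution $R$ and apply the algorithms above to it. Set
$$
\alpha=\frac\epsilon k,\qquad\delta=\frac{\alpha^2}{24},\qquad t_0=\tfrac32\log\frac1\delta,\qquad b=\Bigl\lceil\log_2\frac{2e^{2t_0+2}}{\delta^2}\Bigr\rceil=O(L).
$$

For a product $\nu$ on the first $m$ variables, let $V_\nu$ be the span of the functions $\prod_je_j(x_j)$ in which $e_j=\sqrt{\nu_j}$ for all but at most $b$ indices $j$. Completing each $\sqrt{\nu_j}$ to an orthonormal basis of $\mathbb R^T$ gives an orthonormal basis of $V_\nu$, consisting of at most $(MT)^b$ product functions. The square of any unit vector of $V_\nu$ is a probability distribution.

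For $m=1,\dots,M$ we build a distribution $R_{[m]}$ on the first $m$ variables.

1. Form a list of products. For $m=1$ it contains only the uniform distribution. For $m>1$, draw $\lceil\delta^{-2}\log(100kM)\rceil$ points $x$ from $R_{[m-1]}$ and list the products $R_{[m-1]}^x$, each extended by a uniform $m$th marginal.
2. Take $N=(MT)^{O(L)}$ fresh observations and keep their first $m$ variables. Write $\hat{\mathbb E}$ for the average over them, and initialize $R$ to be uniform.
3. While some listed $\nu$ has a unit vector $\psi\in V_\nu$ with $\kappa=\hat{\mathbb E}[\psi^2/R]>1+\delta$, replace $R$ by $(1-s)R+s\psi^2$, where $s=(\kappa-1)/(2N\kappa^2)$.
4. Set $R_{[m]}=R$.

The test in step 3 asks whether an explicit quadratic form is positive semidefinite. Gaussian elimination decides this and supplies $\psi$ when the answer is no.

The final distribution $R_{[M]}$ is positive and is a linear combination of $(MT)^{O(L)}$ product functions. Its conditionals can be computed in time $(MT)^{O(L)}$ by summing each factor separately.

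## IV. Results

### A. Known distributions

**Theorem 1.** *Given any known distribution $R$, one can find with probability at least $0.99$ a mixture $Q$ of product distributions such that*
$$
\mathrm{TV}(R,Q)\le\min_{Q^*\in\mathcal M_k}\mathrm{TV}(R,Q^*)+\epsilon,
$$
*in either of two ways:*

*(a) with $k$ components, in time $\mathrm{poly}(MT)\exp[O(kL^6/\epsilon^2)]$;*

*(b) with $O(k/\epsilon^2)$ components, in time $\mathrm{poly}(MT)\exp[O(L^6/\epsilon^2)]$.*

*In the same running times one can instead achieve $H(R,Q)\le6\min_{Q^*\in\mathcal M_k}H(R,Q^*)+\epsilon$. Part (b) then needs only $O(k/\epsilon)$ components.*

The proof is in Appendix A. In matrix language, this is an additive approximation scheme for nonnegative factorization in the entrywise $\ell_1$ norm, for tensors of any order. It reads only polynomially many conditionals in $M$, although the tensor has $T^M$ entries.

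### B. Unknown distributions

**Theorem 2.** *There is an absolute constant $C$ with the following property. Given $(MT)^{O(L)}$ independent observations from any distribution $P$ on $\Omega$, one can find with probability at least $0.9$ a mixture $Q$ of product distributions such that*
$$
H(P,Q)\le C\min_{Q^*\in\mathcal M_k}H(P,Q^*)+\epsilon,
$$
*in either of two ways:*

*(a) with $k$ components, in time $(MT)^{O(L)}\exp[O(kL^6/\epsilon^2)]$;*

*(b) with $O(k/\epsilon)$ components, in time $(MT)^{O(L)}\exp[O(L^6/\epsilon^2)]$.*

The proof is in Appendix B. If the model is correct, the output has $\mathrm{TV}(P,Q)\le\sqrt{2\epsilon}$. At constant accuracy the exponent of $M$ is $O(\log k)$, which matches the statistical query lower bound coming from parities of $\log_2k$ variables [3,16].

### C. Real-valued data

**Corollary.** *Let $P$ be any distribution on $[0,1]^M$ and let $V\ge1$. Theorem 2 remains true if the minimum is replaced by the infimum over all mixtures of $k$ products of densities of variation at most $V$. Here $T=O(MV/\epsilon)$, and the marginals of the output components are histograms.*

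*Proof.* Use $T=\lceil MV/\epsilon\rceil$ equal bins. Apply Theorem 2 to the binned data, and spread each cell's fitted mass uniformly over the cell to obtain $Q$.

Let $Q^*$ be a comparison mixture and $\bar Q^*$ its average over cells. Averaging changes a density of variation at most $V$ by at most $V/T$ in $L^1$, so $H(Q^*,\bar Q^*)\le\epsilon$. Since binning cannot increase $H$, Theorem 2 and the triangle inequality give $H(\bar Q^*,Q)=O(H(P,Q^*)+\epsilon)$. A further triangle inequality and a rescaling of $\epsilon$ complete the proof. ∎

Each Bernstein basis density of degree $d$ is unimodal and bounded by $d+1$. Taking $V=2(d+1)$, the fit therefore competes with all of Newman's $k$-component Bernstein models of degree at most $d$ simultaneously.

### D. The cost of using few components

The exponential time hypothesis (ETH) is equivalent to the statement that 3SAT formulas of size $s$ cannot be decided in time $2^{o(s)}$ [17]. We use its version for randomized algorithms.

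**Theorem 3.** *There are constants $\epsilon_0,C_0>0$ such that, given an integer $k$ and an explicit table $R$ with $M=3$, it is NP-hard to distinguish the following cases:*

- *$R\in\mathcal M_k$;*
- *$\mathrm{TV}(R,Q)>\epsilon_0$ for every mixture $Q$ of at most $(1+\epsilon_0)k$ products.*

*Under ETH they cannot be distinguished in time $\mathrm{poly}(T)\exp(k/\log^{C_0}k)$.*

The proof is in Appendix C. Thus the dependence on $k$ in Theorem 1(a) is optimal up to logarithmic factors in the exponent, and Theorem 1(b) needs some constant-factor excess of components.

## V. Discussion

We have shown that the cost of fitting a latent class model depends sharply on how strictly the number of components is enforced. At fixed accuracy, insisting on $k$ components costs time essentially exponential in $k$, whereas a constant multiple of $k$ costs only quasi-polynomial time.

The second algorithm also selects the number of components approximately. Suppose a known $R$ is within $\epsilon$ of $\mathcal M_{k_0}$ in total variation. Since $\mathrm{TV}(R,Q)=\mathbb E_R(1-Q/R)_+$ can be estimated by sampling, we can run Theorem 1(b) for $k=1,2,4,\dots$ until the estimated error is at most $5\epsilon/2$. This gives error at most $3\epsilon$ with $O(k_0/\epsilon^2)$ components, without knowledge of $k_0$.

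The results have limits. The constants and logarithmic powers are too large for practical use, and we prove nothing about EM or the Gibbs sampler. The guarantees concern the quality of the fit and not the recovery of parameters. The running time is exponential in $1/\epsilon^2$, so the bounds of [2,3] remain better when $k$ is fixed and $\epsilon$ is very small. We do not know whether $O(k)$ components can be fitted to a known distribution in time polynomial in $k$.

## Appendix A: Proof of correctness for the Monte Carlo search

### 1. Predictive products

The first lemma says that a product overlapping $R$ is close to many of the predictive products of $R$. For a nonnegative function $\sigma$, we write $\sigma(E)$ for its sum over a set $E$.

**Lemma 1.** *Let $R>0$, let $\mu$ be a product, and let $K,t>0$ be arbitrary. Put $\sigma=\min(\mu,KR)$ and $E=\{x:\rho(\mu,R^x)\le t\}$. Then*
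$$
\sigma(E^c)\le\sqrt K\,e^{-t},\qquad R(E)\ge\frac{\sigma(\Omega)-\sqrt K\,e^{-t}}K.
$$

*Proof.* Let $A_j(x)=1-H(\mu_j,R^x_j)$, which is positive and depends only on $x_1,\dots,x_{j-1}$. The functions $a\mapsto\sqrt{\mu_j(a)R^x_j(a)}/A_j(x)$ are the conditionals of a probability distribution. Hence
$$
1=\sum_x\frac{\sqrt{\mu(x)R(x)}}{\prod_jA_j(x)}\ge\sum_x\sqrt{\mu(x)R(x)}\;e^{\rho(\mu,R^x)}.
$$
The first claim follows from $\sigma\le\sqrt{K\mu R}$, and the second from $R\ge\sigma/K$. ∎

### 2. Starting points

Closeness in $\rho$ does not bound relative entropy, because $\mu$ may use values that $R$ almost never produces. We show that such values can be discarded. We need the standard inequality
$$
\mathrm{KL}(f\Vert g)\le2(2+\log B)\,H(f,g)\qquad\text{for distributions with }f\le Bg.\tag{4}
$$
To prove it, put $z=\sqrt{f/g}$ and average under $g$ the bound
$$
2z^2\log z-z^2+1\le\bigl(2+2\max(0,\log z)\bigr)(z-1)^2.
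$$
The right side minus the left vanishes at $z=1$. For $z<1$ its derivative is $4(z-1-z\log z)\le0$. For $z\ge1$ its derivative starts at zero and its second derivative is $6-4/z-2/z^2\ge0$.

**Lemma 2.** *Fix a product $\mu$, and generate $\nu$ as in Section III B. With probability at least $\epsilon/(4K)$ there is a product $\bar\mu$ such that*
$$
\mathrm{KL}(\bar\mu\Vert\nu)\le D,\qquad\sum_x\bigl(\min(\mu,KR)-\bar\mu\bigr)_+\le\epsilon.
$$

*Proof.* Define $\sigma$ and $E$ as in Lemma 1. If $\sigma(\Omega)\le\epsilon$, take $\bar\mu=\nu$. Otherwise our choice of $t$ gives $\sigma(E^c)\le\epsilon/2$ and $R(E)\ge\epsilon/(2K)$.

Let $\omega$ be the product of the exact marginals of $W$. By Hoeffding's inequality, with probability at least $\frac12$ given $y$, every $\hat\omega_j(a)$ is within $1/(MT)$ of $\omega_j(a)$. In that case $\nu\ge(1+1/M)^{-M}\omega\ge\omega/e$. Assume that this holds and that $y\in E$. Together these events have probability at least $\epsilon/(4K)$.

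For $x\in E$ the triangle inequality gives $\rho(R^x,R^y)\le4t$, and so $W(x)=R(x)\ge\sigma(x)/K$. For all $x$ we have $\rho(W^x,R^y)\le4t$ by construction. Since $\omega_j=\mathbb E_{x\sim W}W_j^x$, convexity gives $\rho(\omega,R^y)\le4t$. Therefore $\rho(\mu,\omega)\le9t$.

Let $S_j=\{a:\mu_j(a)>\Lambda\omega_j(a)\}$. Because $\Lambda\ge4$, we have $(\sqrt{\mu_j}-\sqrt{\omega_j})^2\ge\Lambda\omega_j/4$ on $S_j$. It follows that
$$
\sum_j\omega_j(S_j)\le\frac8\Lambda\,\rho(\mu,\omega)\le\frac{\epsilon}{4K}.
$$
The product set $B=\{x:x_j\notin S_j\text{ for all }j\}$ thus satisfies
$$
\sigma(B^c)\le\sigma(E^c)+K\,W(B^c)\le\tfrac34\epsilon,\qquad\mu(B)\ge\sigma(B)\ge\tfrac14\epsilon.
$$

Let $\bar\mu$ be $\mu$ conditioned on $B$. It is a product and dominates $\sigma$ on $B$, which proves the second claim. Moreover,
$$
\rho(\bar\mu,\mu)=\sum_j\Bigl(1-\sqrt{\mu_j(S_j^c)}\Bigr)\le-\tfrac12\log\mu(B)\le t,
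$$
so $\rho(\bar\mu,\omega)\le16t$. We also have $\bar\mu_j\le(4\Lambda/\epsilon)\,\omega_j$. Applying (4) to each variable gives $\mathrm{KL}(\bar\mu\Vert\omega)\le D-1$. The first claim now follows from $\nu\ge\omega/e$. ∎

### 3. A single move

**Lemma 3.** *Let $\mu$ and $\nu>0$ be products with $\mathrm{KL}(\mu\Vert\nu)\le D$, and let $G:\Omega\to[0,1]$. If the proposal (3) is computed from a point $x$ drawn from $\mu$, then*
$$
\mathbb E\bigl[\mathrm{KL}(\mu\Vert\nu)-\mathrm{KL}(\mu\Vert\nu')\bigr]\ge\eta\bigl(\mathbb E_\mu G-\mathbb E_\nu G-\tfrac12\epsilon\bigr).
$$

*Proof.* Let $m_j=\mathbb E_\nu[G\mid x_1,\dots,x_j]$ and $\Delta_j=m_j-m_{j-1}$, and put $Y=\sum_j\Delta_j^2$. We use the inequality $\log(1+u)\ge u-u^2$, valid for $u\ge-\frac12$.

We first bound $\mathbb E_\mu Y$. Put $c_j=\frac12-m_{j-1}$, so that $|c_j|\le\frac12$, and let $Z=\prod_j(1+c_j\Delta_j)$. The $\Delta_j$ are martingale differences under $\nu$, so $Z\nu$ is a probability distribution. The inequality $\mathrm{KL}(\mu\Vert Z\nu)\ge0$ then gives $\mathbb E_\mu\log Z\le D$.

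On the other hand, summing the identity
$$
(m_j-\tfrac12)^2-(m_{j-1}-\tfrac12)^2=\Delta_j^2-2c_j\Delta_j
$$
shows that $\sum_jc_j\Delta_j\ge Y/2-1/8$. Hence $\log Z\ge Y/4-1/8$, and
$$
\mathbb E_\mu Y\le4D+\tfrac12.
$$

Suppose for the moment that the conditional expectations in (3) are exact, and write $g_j$ for the resulting value of $\hat g_j$. The decrease in relative entropy is
$$
\sum_j\sum_a\mu_j(a)\log\bigl(1+\eta g_j(a)\bigr).
$$
The function $g_j$ is determined by $x_1,\dots,x_{j-1}$, and $g_j(x_j)=\Delta_j$. Because $\mu$ is a product, $x_j$ has law $\mu_j$ given the earlier variables. The expected decrease is therefore
$$
\mathbb E_\mu\sum_j\log(1+\eta\Delta_j)\ge\eta(\mathbb E_\mu G-\mathbb E_\nu G)-\eta^2\bigl(4D+\tfrac12\bigr).
$$
The subtracted term equals $\eta\epsilon/4$.

Finally, each $\hat m_j(a)$ is unbiased with standard deviation at most $\epsilon/(16M)$, so $\mathbb E|\hat g_j(a)-g_j(a)|\le\epsilon/(8M)$. The function $u\mapsto\log(1+\eta u)$ is $2\eta$-Lipschitz on $[-1,1]$. Using the estimates thus loses at most a further $\eta\epsilon/4$. ∎

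### 4. Proof of Proposition 1

Extend $J$ to all nonnegative functions by the same formula. Since $0\le\varphi'\le1$,
$$
J(f)-J(g)\le\sum_x(f-g)_+.\tag{5}
$$

*A good start.* Let $\sum_r\pi_r\mu^r$ attain the maximum $J^*$ over $\mathcal M_p$. Some grid vector $w$ has $w_r\ge\pi_r-1/q$ for all $r$. By (5), replacing $\pi$ with $w$ lowers $J$ by at most $\epsilon$.

Replacing each $\mu^r$ with $\min(\mu^r,KR)$ then leaves $J$ unchanged. Indeed, wherever a component of positive weight is truncated, the argument of $\varphi$ remains at least $\gamma K/q=2$.

The trial chooses this $w$, and Lemma 2 succeeds for every $r$, with probability at least
$$
\Bigl(\frac{\epsilon}{4K(q+1)}\Bigr)^p=e^{-O(p\ell)}.
$$
Fix such a start and the corresponding products $\bar\mu^r$. By (5), the mixture $\bar Q=\sum_rw_r\bar\mu^r$ has $J(\bar Q)\ge J^*-2\epsilon$. Call a mixture $Q$ *good* if $J(Q)\ge J(\bar Q)-\epsilon$.

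*A guided process.* For the analysis only, change the rounds in two ways. Draw the point for component $r$ from $\bar\mu^r$ instead of $\nu^r$. Accept its proposal exactly when this decreases $\mathrm{KL}(\bar\mu^r\Vert\nu^r)$. Each of these relative entropies then stays at most $D$, and the potential
$$
U=\sum_rw_r\,\mathrm{KL}(\bar\mu^r\Vert\nu^r)\in[0,D]
$$
never increases.

The function $G$ is the gradient of the concave function $J$ at the current mixture $Q$. If $Q$ is not good, then
$$
\sum_rw_r\bigl(\mathbb E_{\bar\mu^r}G-\mathbb E_{\nu^r}G\bigr)\ge J(\bar Q)-J(Q)>\epsilon.
$$
By Lemma 3 the conditional expected decrease of $U$ in that round is at least $\eta\epsilon/2$, since rejecting harmful proposals only helps. The total decrease is at most $D$. Hence the probability that none of the $n$ recorded mixtures is good is at most $2D/(n\eta\epsilon)\le\frac12$.

*Removing the guide.* Compare the laws of the complete histories of the guided and actual processes. Given the past, each point $x$ contributes at most $D$ to their relative entropy, the completions contribute nothing, and each acceptance decision contributes $\log2$. By the chain rule the total is at most $np(D+1)$.

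Let $u$ be the probability that the actual process records a good mixture. The data processing inequality, applied to this event, gives
$$
np(D+1)\ge\tfrac12\log(1/u)-\log2.
$$
Thus $u\ge\frac14e^{-2np(D+1)}=\exp[-O(p\ell^6/\epsilon^2)]$.

*Selection.* After $\exp[O(p\ell^6/\epsilon^2)]\log(2/\beta)$ trials, some recorded mixture has $J\ge J^*-3\epsilon$ with probability at least $1-\beta/2$. Each value of $J$ is the mean under $R$ of a computable function with values in $[0,1/\gamma]$. By Hoeffding's inequality, all recorded values can be estimated to within $\epsilon/2$ in the stated time, with probability at least $1-\beta/2$. Choosing the largest estimate loses at most $\epsilon$. ∎

### 5. Adding components

**Lemma 4.** *For every distribution $Q$, every $Q^*\in\mathcal M_k$, and $0<\gamma\le\frac12$, some product $\mu$ satisfies*
$$
F\bigl((1-\gamma)Q+\gamma\mu\bigr)\ge F(Q)+\gamma\bigl[F(Q^*)-F(Q)\bigr]-\frac{3k}{2\lambda}\gamma^2.
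$$

*Proof.* Write $Q^*=\sum_r\pi_r\mu^r$. Let $v=\min(1,2R/Q^*)$, so that $F(vQ^*)=F(Q^*)$, and let $G=\varphi'(Q/R)$. Since $F$ is monotone and $\varphi'$ is $1/(2\lambda)$-Lipschitz,
$$
F\bigl((1-\gamma)Q+\gamma\mu^r\bigr)\ge F(Q)+\gamma\sum_xG\,(v\mu^r-Q)-\frac{\gamma^2}{4\lambda}\sum_{x:\,Q\le4R}\frac{(v\mu^r-Q)^2}R.
$$
Points with $Q>4R$ contribute no remainder, because the argument of $\varphi$ stays above 2 there.

Average over $r$ with weights $\pi_r$. By concavity the linear term becomes at least $\gamma[F(Q^*)-F(Q)]$. Since $\pi_rv\mu^r\le2R$, the last sum averages to at most
$$
\sum_{r,x}\frac{\pi_r(v\mu^r)^2}R+\sum_{x:\,Q\le4R}\frac{Q^2}R\le2k+4\le6k.
$$
Some $r$ does at least as well as the average. ∎

### 6. Proof of Theorem 1

Fix any $Q^*\in\mathcal M_k$. We claim that both algorithms return, with probability at least $0.99$, a mixture $Q$ with
$$
F(Q)\ge F(Q^*)-5\epsilon.\tag{6}
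$$
For the first algorithm this is Proposition 1 with $p=k$ and $\gamma=1$.

For the second, put $e_i=F(Q^*)-F(Q_i)$ and $A=3k/(2\lambda)$. If all searches succeed, Lemma 4 and Proposition 1 give
$$
e_{i+1}\le(1-\gamma)e_i+A\gamma^2+4\gamma\epsilon,\qquad\gamma=\frac2{i+3}.
$$
We have $e_1\le1\le A$ and $(i+2)/(i+3)^2\le1/(i+4)$. Induction therefore yields $e_i\le4\epsilon+4A/(i+3)$, so $e_{k'}\le5\epsilon$. For $\lambda=\epsilon$ or $\lambda=1$, every call has $\ell=O(L)$, which gives the stated running times.

It remains to verify (1) and (2). The difference $\min(u,1)-\varphi(u)$ is nonnegative and has its maximum $\lambda/4$ at $u=1$. Since $\sum_x\min(R,Q)=1-\mathrm{TV}(R,Q)$, this proves (1).

For $\lambda=1$ we have $\frac34-F(Q)=\sum_xR\,f(Q/R)$, where
$$
f(u)=\tfrac34+\tfrac12(u-1)-\varphi(u)=\begin{cases}(u-1)^2/4,&u\le2,\\(2u-3)/4,&u\ge2.\end{cases}
$$
We claim that $\frac14(\sqrt u-1)^2\le f(u)\le\frac32(\sqrt u-1)^2$. For $u\le2$ this says $1\le(\sqrt u+1)^2\le6$. For $u\ge2$ the two bounds reduce to $u+2\sqrt u\ge4$ and $(2\sqrt u-3)^2\ge0$. Summing against $R$ proves (2).

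Combining (6) with (1) gives $\mathrm{TV}(R,Q)\le\mathrm{TV}(R,Q^*)+6\epsilon$. Combining it with (2) gives $H(R,Q)\le6H(R,Q^*)+10\epsilon$. Rescaling $\epsilon$ completes the proof. ∎

## Appendix B: Proof of correctness for fitting from observations

Let $Q^*=\sum_r\pi_r\mu^r$ minimize $H(P,\cdot)$ over $\mathcal M_k$, and call the minimum $H^*$. Retain the components of positive weight for which $\sum_x\sqrt{P\mu^r}\ge\alpha$. By subadditivity of the square root, the others contribute at most $k\alpha=\epsilon$ to $\sum_x\sqrt{PQ^*}$.

If no component is retained, then $H^*\ge\frac12$ and Theorem 2 holds for any output, provided $C\ge2$. Otherwise the renormalized mixture $Q^\circ$ of the retained components has $H(P,Q^\circ)\le H^*+\epsilon$.

At stage $m$ we restrict all distributions to the first $m$ variables. This preserves the inequality $\sum_x\sqrt{P\mu^r}\ge\alpha$.

### 1. Likelihood ascent

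In step 3 of Section III E, the nonnegative ratio $\psi^2/R$ has empirical mean $\kappa>1$. Hence $\hat{\mathbb E}(\psi^2/R-1)^2\le N\kappa^2$, and the update raises $\hat{\mathbb E}\log R$ by at least
$$
s(\kappa-1)-s^2N\kappa^2=\frac{(\kappa-1)^2}{4N\kappa^2}\ge\frac{\delta^2}{16N}.
$$
This log-likelihood starts at $-m\log T$ and never exceeds zero. The loop therefore stops after $(MT)^{O(L)}$ updates.

Let $\mathcal C$ be the convex hull of all the squares $\psi^2$ allowed at this stage. On termination, $\hat{\mathbb E}[c/R]\le1+\delta$ for every $c\in\mathcal C$. We claim that with probability at least $1-1/(100M)$,
$$
\mathbb E_P\,\frac{sc}{(1-s)R+sc}\le s+2\delta\qquad\text{for all }c\in\mathcal C,\ 0<s<1.\tag{7}
$$

By Jensen's inequality the corresponding empirical mean is at most $s+\delta$. The integrand lies in $[0,1]$, and each of its superlevel sets has the form $\{f>0\}$ with $f$ in the span of $\mathcal C$ and the constants. This space has dimension $(MT)^{O(L)}$ and is fixed before the observations are drawn. Its dimension bounds the VC dimension of these sets.

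By the Vapnik–Chervonenkis theorem [18], a sample of size polynomial in the VC dimension, $1/\delta$, and $\log M$ estimates the probabilities of all these sets to within $\delta$, with the required confidence. We take $N$ to be this size. Integrating over levels proves (7).

### 2. Truncated expansions

Suppose $\rho(\mu,\nu)\le t_0+1$ for a product $\mu$ and a listed $\nu$. We claim that some $c\in\mathcal C$ has
$$
H(c,\mu)\le\delta^2/2,\qquad\text{and hence}\qquad\mathrm{TV}(c,\mu)\le\delta.\tag{8}
$$

Split each $\sqrt{\mu_j}$ into its parts parallel and orthogonal to $\sqrt{\nu_j}$. The orthogonal part has squared norm $z_j\le2H(\mu_j,\nu_j)$. Expand $\sqrt\mu$ accordingly. Terms with at most $b$ orthogonal factors lie in $V_\nu$, and the others are orthogonal to $V_\nu$.

The total squared norm of the latter is the probability that a sum of independent Bernoulli variables with means $z_j$ exceeds $b$. This is at most
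$$
2^{-b}\prod_j(1+z_j)\le2^{-b}e^{2t_0+2}\le\delta^2/2.
$$
If $\psi$ is the normalized projection of $\sqrt\mu$ onto $V_\nu$, then $\sum_x|\psi|\sqrt\mu\ge1-\delta^2/2$. Thus $c=\psi^2$ satisfies (8).

### 3. Induction over the variables

We show that at every stage, each retained component $\mu$ has a listed $\nu$ with $\rho(\mu,\nu)\le t_0+1$. This holds for $m=1$, where $\rho\le1$.

Suppose it holds at stage $m$. Take $c$ from (8), write $R=R_{[m]}$, and let $B=\{c>R/\delta\}$. With $s=\delta$, the integrand in (7) is at least $\frac12$ on $B$, so $P(B)\le6\delta=\alpha^2/4$. By Cauchy–Schwarz,
$$
\alpha\le\sum_x\sqrt{P\mu}\le\sqrt{P(B)}+\sqrt{\mu(B^c)}.
$$
Hence $\mu(B^c)\ge6\delta$, and
$$
\sum_x\min(\mu,R/\delta)\ge\sum_{x\in B^c}\min(\mu,c)\ge5\delta.
$$

Apply Lemma 1 with $K=1/\delta$ and $t=t_0$. A point $x$ drawn from $R$ has $\rho(\mu,R^x)\le t_0$ with probability at least $4\delta^2$. The next list therefore uses such a point except with probability at most $1/(100kM)$. Appending a uniform marginal increases $\rho$ by at most 1, which completes the induction step.

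By a union bound, the induction and (7) hold at all stages with probability at least $0.98$.

### 4. Proof of Theorem 2

At the last stage, (8) and convexity give $c\in\mathcal C$ with $H(c,Q^\circ)\le\delta^2/2$. Consequently $H(P,c)=O(H^*+\epsilon)$. Write $R=R_{[M]}$ and put
$$
u=\frac{c-R}{c+R},\qquad X=\mathbb E_cu=\frac12\sum_x\frac{(c-R)^2}{c+R}.
$$
Then $|u|\le1$, $H(c,R)\le X$, and $\mathbb E_cu^2\le2X$. Equation (7) with $s=\frac12$ gives $\mathbb E_Pu\le4\delta$.

Now use the identity $c-P=2\sqrt c\,(\sqrt c-\sqrt P)-(\sqrt c-\sqrt P)^2$ and Cauchy–Schwarz:
$$
X-4\delta\le\sum_x(c-P)u\le4\sqrt{X\,H(P,c)}+2H(P,c)\le\tfrac12X+10H(P,c).
$$
Thus $H(c,R)\le20H(P,c)+8\delta$. By the triangle inequality, both $H(P,R)$ and $H(R,Q^*)$ are $O(H^*+\epsilon)$.

Apply the Hellinger version of Theorem 1 to $R$, at a cost of $(MT)^{O(L)}$ per conditional. Its output satisfies $H(R,Q)=O(H^*+\epsilon)$, and hence $H(P,Q)=O(H^*+\epsilon)$. Rescaling $\epsilon$ completes the proof. ∎

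## Appendix C: Proof of the lower bound

We use the following consequence of Dinur's PCP theorem [19] and the linear reductions of Papadimitriou and Yannakakis [20]. There are constants $\xi,\Delta>0$ and a polynomial-time map from 3SAT formulas of size $s$ to pairs $(\Gamma_0,k_0)$ with these properties:

- $\Gamma_0$ is a simple graph of maximum degree at most $\Delta$ with $e_0\le s\,\mathrm{polylog}\,s$ edges.
- If the formula is satisfiable, $\Gamma_0$ has a vertex cover of size at most $k_0$.
- Otherwise every vertex cover has size at least $(1+\xi)k_0$.

We may assume $k_0\le e_0\le\Delta k_0$, since the other cases are trivial to decide.

### 1. From graphs to tables

Give every vertex of $\Gamma_0$ color 1. Insert four new vertices into each edge, colored $2,3,1,2$ in order. The resulting graph $\Gamma$ is properly colored and has no cycle shorter than 15.

Inserting two vertices into an edge raises the minimum size of a vertex cover by exactly one. Put $k=k_0+2e_0$ and $\xi'=\xi/(1+2\Delta)$. Then the minimum cover of $\Gamma$ has size at most $k$ in the satisfiable case and at least $(1+\xi')k$ otherwise. The number of edges is $5e_0\le5k/2$.

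For $j=1,2,3$, consider the equivalence relation on edges generated by sharing a vertex whose color is not $j$. Define the $j$th coordinate of an edge to be its class under this relation.

Two distinct edges with the same $j$th coordinate are the end edges of a path whose interior vertices avoid color $j$. The interior of such a path cannot contain all four vertices inserted into one edge, so the path has at most eight edges. Two paths of this length with the same end edges have at most 14 edges between them. Their union is then a tree, so the paths coincide.

If two distinct edges agree in two coordinates, the interior of their connecting path therefore uses only the third color. It must be a single vertex. Conversely, edges sharing a vertex of color $j$ agree in the other two coordinates, and by uniqueness of the path they differ in the $j$th.

Thus distinct edges give distinct points, and two points differ in exactly one coordinate precisely when their edges are adjacent. No four of the points form an axis-parallel rectangle, since that would give a 4-cycle in $\Gamma$. Let $R$ be the uniform distribution on these points, with $T=5e_0$.

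### 2. Proof of Theorem 3

Suppose $\Gamma$ has a vertex cover of size $k$. Assign each edge to a covering vertex. The edges assigned to one vertex lie on an axis-parallel line, and the uniform distribution on a subset of such a line is a product. Hence $R\in\mathcal M_k$.

Conversely, suppose $Q=\sum_rw_r\mu^r$ has at most $(1+\epsilon_0)k$ components and $\mathrm{TV}(R,Q)\le\epsilon_0$. Let $\zeta_r$ be the mass of $\mu^r$ outside the support of $R$, so that $\sum_rw_r\zeta_r\le\epsilon_0$. We claim that for each $r$ the edges at some single vertex have $\mu^r$-mass at least $1-10\sqrt{\zeta_r}$. We may assume $\zeta_r<1/100$.

Draw $x$ and $y$ independently from $\mu^r$. Each of the eight points obtained by taking every coordinate from either $x$ or $y$ also has law $\mu^r$. With probability at least $1-8\zeta_r$ all eight lie in the support of $R$. Since the support contains no rectangle, $x$ and $y$ are then equal or adjacent edges.

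It follows that for some edge $uv$, the edges meeting $u$ or $v$ have mass at least $1-8\zeta_r$. Let $a_u$ and $a_v$ be the masses of the edges other than $uv$ at $u$ and at $v$. An edge of the first kind is never equal or adjacent to one of the second, so $2a_ua_v\le8\zeta_r$. Thus $\min(a_u,a_v)\le2\sqrt{\zeta_r}$, and one of $u,v$ has the claimed property.

By concavity of the square root, the chosen vertices cover edges of $Q$-mass at least $1-10\sqrt{\epsilon_0}$, and hence of $R$-mass at least $1-11\sqrt{\epsilon_0}$. Adding one endpoint of each remaining edge gives a vertex cover of size at most $(1+\epsilon_0+28\sqrt{\epsilon_0})k$. For a small enough constant $\epsilon_0$ this is less than $(1+\xi')k$, so the formula is satisfiable.

This proves NP-hardness. Since $k,T\le s\,\mathrm{polylog}\,s$, a running time of $\mathrm{poly}(T)\exp(k/\log^{C_0}k)$ would be $2^{o(s)}$ for a large enough $C_0$, contradicting ETH. ∎

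## References

[1] M. E. J. Newman, Mixture models for data with unknown distributions, arXiv:2502.19605 (2025).

[2] J. Feldman, R. O'Donnell, and R. A. Servedio, Learning mixtures of product distributions over discrete domains, *SIAM J. Comput.* **37**, 1536 (2008).

[3] S. Chen and A. Moitra, Beyond the low-degree algorithm: Mixtures of subcubes and their applications, *STOC* (2019), arXiv:1803.06521.

[4] S. L. Gordon, E. Jahn, B. Mazaheri, Y. Rabani, and L. J. Schulman, Identification of mixtures of discrete product distributions in near-optimal sample and time complexity, *COLT* (2024).

[5] A. Bhaskara, A. T. Suresh, and M. Zadimoghaddam, Sparse solutions to nonnegative linear systems and applications, arXiv:1501.01689 (2015).

[6] S. Arora, R. Ge, R. Kannan, and A. Moitra, Computing a nonnegative matrix factorization—provably, *STOC* (2012).

[7] M. Frank and P. Wolfe, An algorithm for quadratic programming, *Naval Res. Logist. Quart.* **3**, 95 (1956).

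[8] J. Q. Li and A. R. Barron, Mixture density estimation, *NIPS* (1999).

[9] M. Hardt and G. N. Rothblum, A multiplicative weights mechanism for privacy-preserving data analysis, *FOCS* (2010).

[10] A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang, Learning the closest product state, arXiv:2411.04283 (2024).

[11] A. Rudi and C. Ciliberto, PSD representations for effective probability models, *NeurIPS* (2021).

[12] Learning Gaussian mixture models using PSD density fitting, arXiv:2612.38154 (2026).

[13] B. G. Lindsay, The geometry of mixture likelihoods: A general theory, *Ann. Statist.* **11**, 86 (1983).

[14] Y. Baraud and L. Birgé, Rho-estimators revisited: General theory and applications, *Ann. Statist.* **46**, 3767 (2018).

[15] A. T. Suresh, Robust hypothesis testing and distribution estimation in Hellinger distance, *AISTATS* (2021).

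[16] A. Blum, M. Furst, J. Jackson, M. Kearns, Y. Mansour, and S. Rudich, Weakly learning DNF and characterizing statistical query learning using Fourier analysis, *STOC* (1994).

[17] R. Impagliazzo, R. Paturi, and F. Zane, Which problems have strongly exponential complexity?, *J. Comput. Syst. Sci.* **63**, 512 (2001).

[18] V. N. Vapnik and A. Ya. Chervonenkis, On the uniform convergence of relative frequencies of events to their probabilities, *Theory Probab. Appl.* **16**, 264 (1971).

[19] I. Dinur, The PCP theorem by gap amplification, *J. ACM* **54**, article 12 (2007).

[20] C. H. Papadimitriou and M. Yannakakis, Optimization, approximation, and complexity classes, *J. Comput. Syst. Sci.* **43**, 425 (1991).
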